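\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,times}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\vphi{\varphi}
\def\Tr{{\rm Tr}\,}
\def\dv{{\rm div}_\mu}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{A mean-square bound for the gaps in the Neumann spectrum of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $0=\omega_0<\omega_1\le\omega_2\le\ldots$ be the square roots of the
Neumann eigenvalues of a convex body in $\RR^n$. We prove that for
$1\le l\le k$,
$$\sum_{j<k}(\omega_{j+1}-\omega_j)^2\le C\,\omega_1\omega_k
\qquad\text{and}\qquad \frac{\omega_k}{k}\le C\,\frac{\omega_l}{l},$$
where $C$ depends neither on the body nor on the dimension. For an interval,
both hold as equalities with $C=1$. The bounds extend to weighted manifolds
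of non-negative Ricci curvature, and to the Dirichlet spectrum of a convex
body, measured from its lowest point. They imply that the ratio of
consecutive eigenvalues is universally bounded, as asked by Funano and Shioya.
\end{abstract}

\section{Introduction}

Let $M$ be a compact, connected Riemannian manifold, possibly with a smooth
boundary. Let $\mu$ be a probability measure on $M$ with a smooth density
$e^{-V}$. We make two assumptions:
\begin{enumerate}
\item[(A)] The curvature is non-negative, i.e., ${\rm Ric}+\nabla^2V\ge0$.
\item[(B)] The boundary is convex. That is, its second fundamental form is
non-negative, and any two interior points are joined by a minimizing geodesic
in the interior.
\end{enumerate}
The main example is the uniform measure on a smooth convex body in $\RR^n$.
Write $L=\triangle-\nabla V\cdot\nabla$, with Neumann boundary conditions.
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\ldots$ be the eigenvalues of $-L$,
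repeated according to multiplicity, and call $\omega_k=\sqrt{\lambda_k}$ the
frequencies.

\begin{theorem}\label{thm1}
Assume (A) and (B). Then for any $k\ge1$,
\begin{equation}\label{gaps}
\sum_{j=0}^{k-1}(\omega_{j+1}-\omega_j)^2\le C\,\omega_1\,\omega_k ,
\end{equation}
where $C>0$ is a universal constant. Consequently,
\begin{equation}\label{ratio}
\frac{\lambda_{k+1}}{\lambda_k}\le 1+C'\Big(\frac{\lambda_1}{\lambda_k}\Big)^{1/4}.
\end{equation}
\end{theorem}

Theorem \ref{thm1} controls the position of the spectrum, and is blind to
multiplicities. Our second result takes them into account.

\begin{theorem}\label{thm2}
Assume (A) and (B). Then for any $1\le l\le k$,
\begin{equation}\label{comp}
\lambda_k\le C\Big(\frac kl\Big)^2\lambda_l ,
\end{equation}
where $C>0$ is a universal constant.
\end{theorem}

Neither theorem survives without convexity. For two balls joined by a thin
neck, $\lambda_1$ is arbitrarily small while $\lambda_2$ is not. Only the
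constants in (\ref{gaps}) and (\ref{comp}) can be improved, since
$\omega_k=k\omega_1$ for an interval.

\medskip
Most of the dimension-free spectral theory of convex bodies concerns
$\lambda_1$. Klartag \cite{K1} used Bochner's formula for the Neumann
Laplacian to prove the thin-shell bound for unconditional bodies. He also
estimated their $\lambda_1$ up to a logarithmic factor, and showed that the
multiplicity of $\lambda_1$ in a smooth, uniformly convex body is at most $n$.
The recent proofs of the Kannan-Lov\'asz-Simonovits conjecture (see
\cite{BK,BKL}) determine $\lambda_1$ up to a universal factor: it is
comparable to the inverse of the largest eigenvalue of the covariance matrix.
Theorem \ref{thm1} shows that this one number also limits the gaps in the
whole spectrum. The frequencies in $[0,\omega_k]$ that lie farther than
$R\omega_1$ from all of the $\omega_j$ form a fraction of at most $C/R$ of
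this interval. The results of \cite{BK,BKL} are not used in our proofs.

\medskip
Inequalities between eigenvalues that do not involve the domain go back to
Payne, P\'olya and Weinberger \cite{PPW}, in the Dirichlet case. Under
non-negative Ricci curvature, Funano and Shioya \cite{FS} bounded
$\lambda_k/\lambda_1$ by a function of $k$ alone. They asked whether
$\lambda_{k+1}/\lambda_k$ is bounded by a universal constant. Liu \cite{Liu}
proved the sharp bound $\lambda_k\le Ck^2\lambda_1$. For convex domains,
Funano \cite{F1,F2} bounded $\lambda_{k+1}/\lambda_k$ by quantities that grow
polynomially with the dimension.

Each of our theorems answers the question of Funano and Shioya, and each
contains Liu's bound. In fact, (\ref{gaps}) and the Cauchy-Schwarz inequality
show that Liu's bound holds for the $k^{th}$ \emph{distinct} non-zero
eigenvalue. We know of no earlier estimate of the form (\ref{gaps}), even with
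a constant depending on the dimension. Its closest relative is the theorem
that a complete non-compact manifold of non-negative Ricci curvature has
spectrum $[0,\infty)$; see \cite{LZ,CL}.

\medskip
The proof of Theorem \ref{thm1} compares two estimates of the resolvent of
$L$ between two sets at distance about $1/\omega_1$. At a real spectral
parameter, the needle decomposition and optimal transport give a lower bound
that is sharp up to a constant factor. Inside a gap, the resolvent decays
exponentially at a rate proportional to the length of the gap, by the argument
of Combes and Thomas \cite{CT}. Subharmonicity then forces the sum of the
squares of the gaps to be small. This last step is the mechanism behind
Beurling's gap theorem (see \cite{Koo}), and it is related to the estimates
for the gaps of Hill's operator in \cite{Kor}. Theorem \ref{thm2} is proven by
multiplying eigenfunctions by oscillating phases, and using a positive
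commutator in the spirit of Mourre \cite{Mo}.

\medskip
One natural statement is not proven here. We do not know whether every
\emph{single} gap satisfies $\omega_{k+1}-\omega_k\le C\omega_1$. This would
replace the exponent $1/4$ in (\ref{ratio}) by $1/2$.

\medskip
Sections \ref{sec2} and \ref{sec3} contain the proof of Theorem \ref{thm1}.
Section \ref{sec4}, which may be read independently, contains that of Theorem
\ref{thm2}. In Section \ref{sec5} we treat non-smooth bodies and Dirichlet
eigenvalues, and deduce a higher-order Buser inequality.

We write $d$ for the distance in $M$ and $P_t=e^{tL}$ for the heat semigroup.
The norm and scalar product of $L^2(\mu)$ are $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$. Integrals are with respect to $\mu$ unless
indicated otherwise. For a Borel set $A$ with $\varepsilon$-neighborhood
$A_\varepsilon$, put
$\mu^+(A)=\liminf_{\varepsilon\to0}\mu(A_\varepsilon\setminus A)/\varepsilon$.
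Positive universal constants are denoted by $c,C,c_1,C_1,\ldots$, and those
without an index may differ between occurrences.

\section{Needles and the heat flow}\label{sec2}

Throughout this section and the next one,
$$T=\frac1{200\,\omega_1}.$$
Our first task is to move a fixed fraction of the mass along geodesics, by a
distance of order $T$, without compressing it.

We use Klartag's needle decomposition \cite[Theorems 1.2 and 1.5]{K2}, applied
in the interior of $M$. Let $A$ be a Borel set with $0<\mu(A)<1$. Then there
exist a $1$-Lipschitz function $u$, a partition of almost all of $M$ into
geodesic segments $I$, and a measurable disintegration
$\mu=\int\mu_I\,d\nu(I)$ into probability measures, with the following
properties. For almost any $I$, the function $u$ is an arclength parameter on
$I$, the measure $\mu_I$ has a log-concave density $\rho_I$ in this parameter,
and $\mu_I(A)=\mu(A)$.

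We also use two facts from \cite{B1} about a log-concave probability density
$\rho$ on an interval, with distribution function $F$ and median $m$. First,
$p\mapsto\rho(F^{-1}(p))$ is concave. Second, a set of measure $p$ has boundary
measure at least $2\rho(m)\min\{p,1-p\}$.

\begin{lemma}\label{needles}
There exist a $1$-Lipschitz function $\psi:M\to[0,10T]$, a probability measure
$m_0$ on $\{\psi\le T\}$, and maps $\tau_r$ $(0\le r\le 9T)$ defined
$m_0$-almost everywhere, such that $\tau_0$ is the identity and
$$\psi(\tau_rx)=\psi(x)+r,\qquad d(\tau_rx,\tau_{r'}x)=|r-r'|.$$
Moreover, the push-forward $m_r$ of $m_0$ under $\tau_r$ satisfies
$m_r\le1000\,\mu$.
\end{lemma}

\emph{Proof:} By Cheeger's inequality there is a set $A$, of measure
$p\in(0,1)$, with $\mu^+(A)\le3\omega_1\min\{p,1-p\}$. Take the needle
decomposition associated with $A$, and let $h_I$ be the value of $\rho_I$ at
its median. By Fatou's lemma,
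$$\mu^+(A)\ge\int\mu_I^+(A\cap I)\,d\nu(I)\ge2\min\{p,1-p\}\int h_I\,d\nu(I).$$
Hence the needles with $h_I\le3\omega_1$ have $\nu$-measure at least $1/2$.

On such a needle, let $J_I$ be the interval between the first and third
quartiles. By concavity, $h_I/2\le\rho_I\le3h_I/2$ on $J_I$. Therefore $J_I$
has length at least $1/(9\omega_1)\ge22T$, and its first half has
$\mu_I$-measure at least $1/8$. Let $\Omega$ be the union of these first
halves, so that $\mu(\Omega)\ge1/16$.

Let $\tau_r$ move a point of $\Omega$ along its needle, increasing $u$ by $r$.
For $r\le9T$ the point stays in $J_I$. Thus $\tau_r$ pushes $\mu|_\Omega$
forward to a measure that is at most $3\mu$.

For some $j\in\{0,\ldots,19\}$, the set
$$\Omega_0=\{x\in\Omega\,;\,u(x)-jT\in[0,T)+20T\ZZ\}$$
has measure at least $1/320$. Let $m_0$ be the normalized restriction of $\mu$
to $\Omega_0$, and let $\psi(x)$ be the distance from $u(x)-jT$ to $20T\ZZ$.
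All of the required properties hold. \hfill$\square$

\medskip
Next we need two standard consequences of (A) and (B). The first is the
logarithmic Harnack inequality (see \cite{W}): for a positive, continuous
function $G$ and $t>0$,
\begin{equation}\label{harnack}
\log P_tG(x)\ge P_t(\log G)(y)-\frac{d(x,y)^2}{4t}\qquad(x,y\in M).
\end{equation}
The second is the evolution variational inequality for the heat flow (see
\cite{AGS,Han}). Write $W_2$ for the quadratic transportation distance and
$H\ge0$ for the entropy relative to $\mu$. Then for probability measures
$m,m'$,
\begin{equation}\label{evi}
W_2(P_tm,m')^2\le W_2(m,m')^2+2t\,H(m').
\end{equation}

Fix $s>0$. With $\psi$ as in Lemma \ref{needles}, set
\begin{equation}\label{amp}
a_1=1_{\{\psi\le T\}},\qquad a_2=\exp\big(-s(3T-\psi)_+\big).
\end{equation}
It is essential that the following bound loses no power of $sT$.

\begin{lemma}\label{lower}
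We have
$\displaystyle\ s\int e^{-s\psi}a_1\cdot(s^2-L)^{-1}\big(e^{s\psi}a_2\big)\ge cT.$
\end{lemma}

\emph{Proof:} Put $\vphi=\psi-(3T-\psi)_+$ and $G=e^{s\vphi}=e^{s\psi}a_2$.
For any real $D$,
$$D+(D-2T)_+\le\frac{D^2+T^2}{2T}.$$
Applying this with $D=\psi(y)-\psi(x)$, we see that
\begin{equation}\label{pt}
\vphi(x)\ge\psi(y)-\frac{d(x,y)^2+T^2}{2T}\qquad\text{whenever }\ \psi(y)\ge5T.
\end{equation}

Let $2T/s\le t\le5T/(2s)$ and $r=2st\in[4T,5T]$. The measure $m_{r+T}$ is
supported in $\{\psi\ge5T\}$, its entropy is at most $7$, and
$W_2(m_r,m_{r+T})\le T$. By (\ref{evi}),
$$W_2(P_tm_r,m_{r+T})^2\le T^2+14t.$$
Integrate (\ref{pt}) against an optimal coupling of these two measures. This
gives
$$\int P_t\vphi\,dm_r\ge\int\psi\,dm_{r+T}-T-\frac{7t}T
=\int\psi\,dm_0+r-\frac{7t}{T}.$$
Now use (\ref{harnack}) with $y=\tau_rx$, and integrate with respect to $m_0$:
$$\int(\log P_tG-s\psi)\,dm_0\ge sr-\frac{7st}T-\frac{r^2}{4t}\ge s^2t-18 .$$
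Since $m_0\le1000\,a_1\mu$, Jensen's inequality yields
$$e^{-s^2t}\int e^{-s\psi}a_1\,P_tG\ge c.$$
This holds for all $t$ in an interval of length $T/(2s)$, and the left-hand
side is non-negative for all $t>0$. The lemma follows from
$(s^2-L)^{-1}=\int_0^\infty e^{-s^2t}P_t\,dt$. \hfill$\square$

\section{The resolvent in a spectral gap}\label{sec3}

The upper bounds for the resolvent do not require convexity. For
${\rm Re}\,z>0$, $x\ge0$ and a $1$-Lipschitz function $\psi$, consider the
operator
$$R_x(z)=e^{-x\psi}\,(z^2-L)^{-1}\,e^{x\psi}$$
on the complex space $L^2(\mu)$.

\begin{lemma}\label{upper}
Let $z=\xi+iy$ with $\xi>0$.
\begin{enumerate}
\item[(i)] If $0\le x<\xi$, then
$\displaystyle\|R_x(z)\|_{op}\le\frac1{|z|(\xi-x)}$.
\item[(ii)] If $y>0$ and $|y-\omega_j|\ge\delta>0$ for all $j\ge0$, then
$\displaystyle\|R_{\delta/8}(z)\|_{op}\le\frac2{y\delta}$.
\end{enumerate}
\end{lemma}

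\emph{Proof:} Let $w=R_x(z)f$. Test the equation
$(z^2-L)(e^{x\psi}w)=e^{x\psi}f$ against $e^{-x\psi}v$, for $v\in H^1(\mu)$.
We obtain
\begin{equation}\label{weak}
z^2\langle w,v\rangle+\langle\nabla w,\nabla v\rangle+q(w,v)=\langle f,v\rangle,
\end{equation}
where
$$q(w,v)=x\int\big(w\,\nabla\psi\cdot\nabla\bar v-\bar v\,\nabla\psi\cdot\nabla w\big)
-x^2\int|\nabla\psi|^2w\bar v .$$

To prove (i), take $v=w$. The first term of $q(w,w)$ is then purely imaginary,
of modulus at most $2x\|w\|\|\nabla w\|$. Multiply (\ref{weak}) by $\bar z$ and
take real parts:
\begin{align*}
|z|\,\|f\|\|w\|&\ge\xi\big(|z|^2-x^2\big)\|w\|^2+\xi\|\nabla w\|^2-2x|y|\,\|w\|\|\nabla w\|\\
&\ge\Big(\xi|z|^2-\xi x^2-\frac{x^2y^2}{\xi}\Big)\|w\|^2
=|z|^2\Big(\xi-\frac{x^2}\xi\Big)\|w\|^2 .
\end{align*}
Since $x^2/\xi\le x$, this gives (i).

For (ii), note that $y\ge\delta$, because $\omega_0=0$. We have
$|z^2+\lambda_j|\ge(y+\omega_j)|y-\omega_j|$, and hence
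$$|z^2+\lambda_j|\ge y\delta,\qquad
\frac{\lambda_j}{|z^2+\lambda_j|}\le\frac{\omega_j}{|y-\omega_j|}\le\frac{2y}\delta .$$
Let $w_j$ be the coefficients of $w$ in an orthonormal eigenbasis, and put
$Q=\sum_j|z^2+\lambda_j||w_j|^2$. Then
$$\|w\|^2\le\frac{Q}{y\delta},\qquad\|\nabla w\|^2\le\frac{2yQ}\delta.$$
Define $v$ by multiplying each $w_j$ by $(z^2+\lambda_j)/|z^2+\lambda_j|$. Then
$\|v\|=\|w\|$ and $\|\nabla v\|=\|\nabla w\|$, and the first two terms in
(\ref{weak}) add up to $Q$. For $x=\delta/8$,
$$|q(w,v)|\le2x\|w\|\|\nabla w\|+x^2\|w\|^2
\le\Big(\frac{2\sqrt2}{8}+\frac1{64}\Big)Q\le\frac Q2 .$$
Thus $y\delta\|w\|^2\le Q\le2\|f\|\|w\|$, which proves (ii). \hfill$\square$

\medskip
\emph{Proof of Theorem \ref{thm1}:} Put $\kappa=1/T=200\,\omega_1$ and
$s=\max\{\omega_k,2\kappa\}$, so that $s\le400\,\omega_k$. Let $\psi$ be given
by Lemma \ref{needles} and $a_1,a_2$ by (\ref{amp}). The function
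$$h(z)=\frac zT\int e^{-(z-\kappa)\psi}a_1\cdot(z^2-L)^{-1}\big(e^{(z-\kappa)\psi}a_2\big)$$
is holomorphic for ${\rm Re}\,z>0$. Since $0\le a_1,a_2\le1$, Lemma
\ref{upper}(i) with $x={\rm Re}\,z-\kappa$ gives
\begin{equation}\label{h1}
|h(z)|\le1\qquad\text{for }\ {\rm Re}\,z\ge\kappa .
\end{equation}
The operator $(s^2-L)^{-1}$ preserves positivity, and $0\le\kappa\psi\le10$.
Hence, by Lemma \ref{lower},
\begin{equation}\label{h2}
h(s)\ge c .
\end{equation}

For $j<k$ write $\delta_j=(\omega_{j+1}-\omega_j)/3$. Call the $j^{th}$ gap
long if $\delta_j\ge3\kappa$. Suppose that $y$ lies in the middle third of a
long gap. Put $z=\kappa+iy$ and $x=\delta_j/8$. Then $|z|\le4y/3$ and $x\le s$.
According to (\ref{amp}),
$$e^{x\psi}a_1\le e^{xT},\qquad e^{-x\psi}a_2\le e^{-3xT}.$$
The factors $e^{\pm(z-\kappa)\psi}$ now have modulus one. Lemma
\ref{upper}(ii) therefore yields
\begin{equation}\label{h3}
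|h(\kappa+iy)|\le\frac{|z|}T\cdot\frac2{y\delta_j}\cdot e^{-2xT}\le e^{-\delta_jT/4}.
\end{equation}

By (\ref{h1}), the subharmonic function $\log|h|$ is non-positive in the
half-plane $\{{\rm Re}\,z\ge\kappa\}$. It is thus at most the Poisson integral
of its boundary values:
$$\log h(s)\le\frac1\pi\int_{-\infty}^\infty
\frac{s-\kappa}{(s-\kappa)^2+y^2}\,\log|h(\kappa+iy)|\,dy .$$
The Poisson kernel here is at least $1/(4\pi s)$ for $|y|\le s$. Keep only the
middle thirds of the long gaps, which have lengths $\delta_j$. From (\ref{h2})
and (\ref{h3}),
$$\frac T{16\pi s}\sum_{j\ {\rm long}}\delta_j^2\le-\log h(s)\le C .$$
So the long gaps contribute at most $Cs/T\le C'\omega_1\omega_k$ to the sum in
(\ref{gaps}). Each of the other gaps is shorter than $9\kappa$, and together
they contribute at most $9\kappa\,\omega_k$. This proves (\ref{gaps}).

Finally, let $g=\omega_{k+1}-\omega_k$. By (\ref{gaps}),
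$g^2\le C\omega_1(\omega_k+g)$. Since $\omega_1\le\omega_k$, it follows that
$g\le C\sqrt{\omega_1\omega_k}$, which implies (\ref{ratio}). \hfill$\square$

\section{Bochner's formula and oscillating test functions}\label{sec4}

In this section (A) and (B) enter only through the Bochner-Reilly formula. It
shows that
\begin{equation}\label{bochner}
\int|\nabla^2u|^2\le\int(Lu)^2
\end{equation}
for any smooth function $u$ that satisfies the Neumann condition; compare
\cite[Section 2]{K1}. For a vector field $b$ we write
$\dv b={\rm div}\,b-\nabla V\cdot b$.

Let $F=(u_1,\ldots,u_l)$ be a system of orthonormal real eigenfunctions with
eigenvalues in $(1/2,1]$. Put $|F|^2=\sum_ru_r^2$, and define $|\nabla F|$,
$|\nabla^2F|$ and $|LF|$ similarly. By (\ref{bochner}),
\begin{equation}\label{norms}
\int|F|^2=l,\qquad\frac l2\le\int|\nabla F|^2\le l,\qquad
\int|\nabla^2F|^2\le\int|LF|^2\le l .
\end{equation}
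We look for a single phase function whose gradient is non-degenerate on a
fixed fraction of the mass of $|F|^2$.

\begin{lemma}\label{phase}
There exist a smooth function $\psi$ and a smooth vector field $b$, tangent to
$\partial M$, such that the function $a=b\cdot\nabla\psi$ satisfies
$$X:=\int a|F|^2\ge cl,$$
$$Y:=\int\Big[\big(a^2+|\nabla\psi|^2+(\dv b)^2\big)|F|^2+|b|^2|\nabla F|^2\Big]\le Cl .$$
\end{lemma}

\emph{Proof:} Set
$$R=\sqrt{|F|^2+|\nabla F|^2+1/4},\qquad\theta=\frac{|\nabla F|^2}{R^2},
\qquad Z=\sum_ru_r\nabla u_r .$$
Then $|\nabla R|^2\le|\nabla F|^2+|\nabla^2F|^2$, so that
$\int|\nabla R|^2\le2l$.

\medskip
{\bf Step 1:} We show that $I:=\int\theta|F|^2$ is at least $cl$. On the one
hand,
$$\int\theta|\nabla F|^2=\int|\nabla F|^2-I-\frac14\int\theta\ge\frac l4-I .$$
On the other hand, $Z$ is tangent to the boundary and
$\dv Z=|\nabla F|^2+F\cdot LF$. Also $|Z|\le|F||\nabla F|$ and
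$|\nabla\theta|\le2(|\nabla^2F|+|\nabla R|)/R$. Integrating by parts and using
(\ref{norms}),
$$\int\theta|\nabla F|^2\le\int\theta|F||LF|
+2\int\frac{|F||\nabla F|}R\big(|\nabla^2F|+|\nabla R|\big)\le6\sqrt{Il}.$$
Since $I\le l$, we get $l/4\le7\sqrt{Il}$, as claimed.

\medskip
{\bf Step 2:} Define functions $\Psi_r$ and vector fields $B_r$ by
$$\Psi_0=\log R,\quad B_0=\frac Z{R^2},\qquad
\Psi_r=\frac{u_r}R,\quad B_r=\frac{\nabla u_r}R\quad(r=1,\ldots,l).$$
Each $B_r$ is tangent to the boundary. In the following sum, the terms with
$\nabla R$ cancel:
$$\sum_{r=0}^lB_r\cdot\nabla\Psi_r
=\frac{Z\cdot\nabla R}{R^3}+\frac{|\nabla F|^2}{R^2}-\frac{Z\cdot\nabla R}{R^3}=\theta .$$
Since $|F|,|\nabla F|\le R$, direct differentiation gives $\sum_r|B_r|^2\le2$
and
$$\sum_{r=0}^l\Big(|\nabla\Psi_r|^2+(\dv B_r)^2\Big)
\le C\,\frac{|\nabla F|^2+|LF|^2+|\nabla R|^2}{R^2}.$$

Let $g_0,\ldots,g_l$ be independent standard gaussian variables, and take
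$\psi=\sum_rg_r\Psi_r$ and $b=\sum_rg_rB_r$. Then $\EE a=\theta$, and
$$\EE a^2\le\sqrt{\EE|b|^4\,\EE|\nabla\psi|^4}\le3\,\EE|b|^2\,\EE|\nabla\psi|^2 .$$
Consequently $\EE X=I\ge cl$ and $\EE Y\le Cl$. For a small universal
$\varepsilon>0$, there is therefore a realization with
$X-\varepsilon Y\ge cl/2$. By the Cauchy-Schwarz inequality $X\le\sqrt{lY}$,
so this realization also satisfies $Y\le l/\varepsilon^2$. \hfill$\square$

\medskip
Write $N(\Lambda)$ for the number of indices $j\ge0$ with
$\lambda_j\le\Lambda$.

\begin{lemma}\label{count}
Suppose that $(\lambda/2,\lambda]$ contains at least $l$ eigenvalues. Then for
any integer $m\ge1$,
$$N(C_1m^2\lambda)\ge c_1ml .$$
\end{lemma}

\emph{Proof:} By scaling the metric we may assume that $\lambda=1$. Let
$\psi,b,a$ be as in Lemma \ref{phase}, and consider the $ml$ functions
$$f_{p,r}=e^{ip\psi}u_r\qquad(p=1,\ldots,m,\ \ r=1,\ldots,l).$$
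Let $S$ be the matrix with entries $\langle f_{p,r},af_{p',r'}\rangle$. Its
trace is $mX\ge cml$. It consists of the $l\times l$ blocks $S_{p-p'}$, where
$$(S_q)_{r,r'}=\int ae^{iq\psi}u_ru_{r'} .$$
By Bessel's inequality, $\|S_0\|_{HS}^2\le\int a^2|F|^2\le Cl$. For $q\ne0$ we
use the identity $iqa\,e^{iq\psi}=b\cdot\nabla e^{iq\psi}$ and integrate by
parts:
$$iq\,(S_q)_{r,r'}=-\int e^{iq\psi}\Big[(\dv b)u_ru_{r'}
+(b\cdot\nabla u_r)u_{r'}+u_r(b\cdot\nabla u_{r'})\Big].$$
Bessel's inequality, applied to each of the three terms, gives
$\|S_q\|_{HS}^2\le Cl/q^2$. Summing over the blocks,
\begin{equation}\label{hs}
\|S\|_{HS}^2\le Cml .
\end{equation}

Let $\Pi$ be the spectral projection of $-L$ on $[0,C_1m^2]$, and let $N$ be
its rank. Since $\sum_{p,r}\|\nabla f_{p,r}\|^2\le Cm^3l$,
$$\sum_{p,r}\|f_{p,r}-\Pi f_{p,r}\|^2\le\frac{Cml}{C_1},\qquad\text{while}\qquad
\sum_{p,r}\|af_{p,r}\|^2\le Cml .$$
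The matrix $S'$ with entries $\langle\Pi f_{p,r},af_{p',r'}\rangle$ has rank at
most $N$. By the last two bounds, the trace norm of $S-S'$ is at most
$Cml/\sqrt{C_1}$. Let $E$ be the orthogonal projection on the range of $S'$.
Then, by (\ref{hs}),
$$cml\le\Tr S=\Tr(ES)+\Tr\big(({\rm Id}-E)(S-S')\big)
\le\sqrt{CNml}+\frac{Cml}{\sqrt{C_1}} .$$
Here $c$ and $C$ do not depend on $C_1$. Choosing $C_1$ large enough, we
conclude that $N\ge c_1ml$. \hfill$\square$

\medskip
\emph{Proof of Theorem \ref{thm2}:} For $j\ge0$, let $l_j$ count those of
$\lambda_1,\ldots,\lambda_l$ that lie in
$(2^{-j-1}\lambda_l,2^{-j}\lambda_l]$. Since $\sum_jl_j=l$, there is an index
$j$ with $l_j\ge2^{-j/2}l/4$. Let $m$ be the smallest integer with
$c_1ml_j\ge k+1$. Then $m\le C2^{j/2}k/l$, and by Lemma \ref{count},
$$\lambda_k\le C_1m^22^{-j}\lambda_l\le C(k/l)^2\lambda_l .$$
\hfill$\square$

\section{Convex bodies and isoperimetry}\label{sec5}

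Let $K\subset\RR^n$ be any convex body. Let $\mu$ be a probability measure on
$K$ whose density is smooth, positive and log-concave in the interior. Define
$\lambda_k(\mu)$ by the min-max principle, over all
$f\in H^1_{loc}({\rm int}\,K)$ with $f,|\nabla f|\in L^2(\mu)$.

\begin{corollary}\label{cor1}
The inequalities (\ref{gaps}), (\ref{ratio}) and (\ref{comp}) hold for the
numbers $\lambda_k(\mu)$. In particular:
\begin{enumerate}
\item[(i)] They hold for the Neumann eigenvalues of $K$. If
$\sigma_1^2\ge\ldots\ge\sigma_n^2$ are the eigenvalues of the covariance matrix
of $K$, then for $1\le l\le\min\{k,n\}$,
$$\sum_{j<k}(\omega_{j+1}-\omega_j)^2\le\frac{C\omega_k}{\sigma_1},
\qquad\omega_k\le\frac{Ck}{l\,\sigma_l}.$$
\item[(ii)] They hold for $\lambda_k=E_k-E_0$, where $E_0<E_1\le\ldots$ are the
Dirichlet eigenvalues of $K$.
\end{enumerate}
\end{corollary}

\emph{Proof:} Exhaust the interior of $K$ by smooth convex bodies $K_i$, and
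let $\mu_i$ be the normalized restriction of $\mu$ to $K_i$. The two theorems
apply to $\mu_i$, so it suffices to show that
$\lambda_k(\mu_i)\to\lambda_k(\mu)$. Restricting test functions gives
$\limsup_i\lambda_k(\mu_i)\le\lambda_k(\mu)$.

For the other direction, pass to a subsequence along which $\lambda_k(\mu_i)$
tends to its lower limit. By Rellich's theorem we may assume that the first
$k+1$ normalized eigenfunctions of $\mu_i$ converge in $L^2_{loc}$. The
measures $\mu_i$ satisfy a logarithmic Sobolev inequality with constant
$C\,{\rm diam}(K)^2$, see \cite{B2}. Hence the squares of these eigenfunctions
are uniformly integrable, and the limits are orthonormal in $L^2(\mu)$. By the
lower semi-continuity of the energy,
$\lambda_k(\mu)\le\liminf_i\lambda_k(\mu_i)$.

Part (i) follows, since linear test functions show that
$\omega_l\le1/\sigma_l$. For (ii), let $\phi>0$ be the normalized Dirichlet
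ground state. It is log-concave by the Brascamp-Lieb theorem \cite{BL}. Take
$d\mu=\phi^2dx$. As $\phi$ is at most a multiple of the distance to
$\partial K$, truncation and cut-off show that compactly supported functions
are dense in our energy space. The map $f\mapsto f\phi$ therefore identifies
$\lambda_k(\mu)$ with $E_k-E_0$. \hfill$\square$

\medskip
We return to the setting of (A) and (B). The $k^{th}$ Cheeger constant is
$$h_k=\inf\,\max_{0\le i\le k}\frac{\mu^+(A_i)}{\mu(A_i)},$$
where the infimum runs over disjoint Borel sets $A_0,\ldots,A_k$ of positive
measure. Liu \cite{Liu} proved that $\lambda_k\le Ck^2h_k^2$. Theorem
\ref{thm2} removes the dependence on $k$.

\begin{corollary}
Under (A) and (B), we have $\lambda_k\le Ch_k^2$ for all $k\ge1$.
\end{corollary}

\emph{Proof:} Let $h>h_k$. Choose disjoint sets with
$\mu^+(A_i)\le h\mu(A_i)$, and put $f_i=1_{A_i}/\sqrt{\mu(A_i)}$. Ledoux's
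inequality \cite{Le} states that
$$\mu(A)-\int_AP_t1_A\le C\sqrt t\,\mu^+(A).$$
Thus $\langle P_tf_i,f_i\rangle\ge3/4$ for $t=c/h^2$. The functions $f_i$ are
orthonormal, so
$$\frac34(k+1)\le\sum_{i=0}^k\langle P_tf_i,f_i\rangle\le N(2/t)+e^{-2}(k+1).$$
Hence $N(2/t)\ge0.6(k+1)$. It follows that $\lambda_l\le2/t$ for some integer
$l$ with $k/3\le l\le k$. By Theorem \ref{thm2},
$\lambda_k\le C\lambda_l\le C'h^2$. \hfill$\square$

\end{document}
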